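\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremm}{Theorem}\numberwithin{theoremm}{subsection}
\newtheorem{lemmma}[theoremm]{Lemma}
\newtheorem{corrollary}[theoremm]{Corollary}
\newtheorem{propposition}[theoremm]{Proposition}
\newtheorem{deffinition}[theoremm]{Definition}

\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Soc}{\operatorname{Soc}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\C}{\operatorname{C}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\al}{\langle\alpha\rangle}
\newcommand{\be}{\langle\beta\rangle}

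\begin{document}

\title{Cycle lengths in finite groups and the size of the terms\\ of the Fitting series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\alpha$ be an automorphism of order $n$ of a finite group $G$, with $m$ fixed points, and let $k$ be the largest number of prime factors, counted with multiplicity, of a cycle length of $\alpha$. We prove that the $k$-th term of the Fitting series of $G$ has index at most $m^{c(n)}$, where $c(n)$ depends only on $n$. No coprimality or solvability is assumed. Neither the term of the Fitting series nor the polynomial form of the bound can be improved in general. This proves a conjecture on almost fixed-point-free automorphisms in its strongest form.
\end{abstract}

\section{Introduction}

\subsection{Motivation and main results}

How much does the cycle structure of a single automorphism $\alpha$ reveal about a finite group $G$? Bors \cite{Bor} studied this question for very long cycles. He showed that a cycle of length at least $\rho|G|$ bounds the index of the solvable radical $\Rad(G)$ by a power of $1/\rho$, and that a cycle of length at least $|G|^e$ with $e>\frac13$ makes $|\Rad(G)|$ grow like a power of $|G|$. These results need $\alpha$ to have large order, and they give no information on the inside of $\Rad(G)$.

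We obtain bounds of the same polynomial shape for automorphisms of any fixed order, and we locate the large subgroup precisely in the Fitting series $1=F_0(G)\leq F_1(G)\leq\cdots$. Two features of the cycle structure replace the long cycle: the number of cycles of length $1$, and the number of prime factors of the other cycle lengths. Write $\Omega(d)$ for the number of prime factors of $d$, counted with multiplicity.

\begin{theoremm}\label{mainTheo}
For every positive integer $n$ there is a constant $c(n)$ with the following property. Let $G$ be a finite group and $\alpha$ an automorphism of $G$ with $\alpha^n=1$. Let $k$ be the maximum of $\Omega(\ell)$ over the cycle lengths $\ell$ of $\alpha$, so that $k\leq\Omega(n)$. Then
\[
[G:F_k(G)]\leq|\C_G(\alpha)|^{c(n)}.
\]
\end{theoremm}

The bound on $[\Rad(G):F_k(G)]$, which is the main part of the work, does not use the classification of finite simple groups (CFSG). The bound on $[G:\Rad(G)]$ does.

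Put $m=|\C_G(\alpha)|$. It has been conjectured that $G$ has a subgroup of index bounded in terms of $n$ and $m$ whose Fitting height is bounded in terms of $\Omega(n)$ alone; see \cite{KMS} and \cite{Khu}. Hartley \cite{Har} bounded $[G:\Rad(G)]$ in terms of $n$ and $m$. When $n$ is prime to $|G|$, the conjecture follows from theorems of Turull \cite{Tur} and Hartley and Isaacs \cite{HI}. Without coprimality, it was known when $n$ is a prime power, by Hartley and Turau \cite{HT}. For general $n$, Khukhro \cite{Khu} recently bounded the Fitting height of $\Rad(G)$ in terms of both $n$ and $m$. For inner automorphisms of order $2$, a polynomial bound is due to Guralnick and Robinson \cite{GR}. Theorem \ref{mainTheo} proves the conjecture for all $n$, with the optimal height and a polynomial index.

\begin{corrollary}\label{mainCor}
(1) If $\alpha^n=1$ and $\alpha$ has at most $|G|^e$ fixed points, then
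\[
|\Rad(G)|\geq|F_{\Omega(n)}(G)|\geq|G|^{1-c(n)e}.
\]

\noindent(2) If $\alpha$ is fixed-point-free, then the Fitting height of $G$ is at most $\Omega(\ell)$ for some cycle length $\ell$ of $\alpha$.

\noindent(3) A locally finite group with an element of order $n$ whose centralizer has finite order $m$ has a normal subgroup of index at most $m^{c(n)}$ which has a normal series of length $\Omega(n)$ with locally nilpotent factors.
\end{corrollary}

Point (2), the case $m=1$, contains the Fitting height conjecture for cyclic groups of automorphisms. Thompson \cite{Tho} proved this for prime order and Berger \cite{Ber} for coprime order. In general, there are the exponential bound of Dade \cite{Dad}, the bound $7\Omega(n)^2$ of Jabara \cite{Jab}, and the bound $2\Omega(n)$ of Ercan and G\"ulo\u{g}lu \cite{EG} for $|G|$ odd.

\begin{propposition}\label{sharpProp}
Let $n>1$. In Theorem \ref{mainTheo}, the index of $F_{\Omega(n)-1}(G)$ is unbounded even for $m=1$, and the index of $F_{\Omega(n)}(G)$ can exceed a fixed positive power of $m$ for arbitrarily large $m$.
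\end{propposition}

\subsection{Outline}

We count, in modules for $G\al$, the subspaces on which $\alpha$ has a minimal polynomial $x^d-\zeta$. Section \ref{sec2} sets up this count. In Section \ref{sec3}, we show that on passing down one layer of the Fitting series, $d$ gains a prime factor, while the count loses only a constant factor and a multiple of $\log m$. This reduces the main results to a statement on $p$-groups of class two, the ``main lemma'' (Lemma \ref{mainLem}), which is proved in Section \ref{sec4}.

The passage from layer to layer, and the count of dimensions of centralizer algebras in Lemma \ref{countLem}, are ideas of Hall and Higman \cite{HH}. Lemma \ref{isoLem} uses regular cycles of affine maps, as studied in \cite{Hor} and \cite{Bor}.

\subsection{Notation and terminology}

Groups are finite, modules are finite-dimensional, and actions are on the right. We fix $n$. The letter $\alpha$ denotes a generator of a cyclic group of order $n$ acting on the groups under discussion, and $X\al$ is the semidirect product. We write $a\lesssim b$ if $a\leq cb$ with $c$ depending only on $n$.

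The lower Fitting series is $G=L_0(G)\geq L_1(G)\geq\cdots$, where $L_{i+1}(G)$ is the nilpotent residual of $L_i(G)$. If $X$ is nilpotent, $X_p$ is its Sylow $p$-subgroup, and $d_p$ is the $p$-part of an integer $d$. For an $\F_p$-space $M$, we put $\overline M=M\otimes\overline{\F}_p$. The letter $\K$ denotes the algebraic closure of a finite field.

\section{Some tools}\label{sec2}

\subsection{Fixed points}

We use two standard facts without further comment. If $\alpha$ has $m$ fixed points on $G$, it has at most $m$ on every $\alpha$-invariant section \cite[Lemma 2.1]{Khu}. Jordan blocks of $\alpha$ have size at most $n$, so on an elementary abelian $p$-section, the generalized $1$-eigenspace has dimension at most $n\log_pm$.

\begin{lemmma}\label{entropyLem}
Let $X\al$ act on a finite set $O$, with $X$ faithful. If $\alpha$ moves at most $\frac1{32}$ of the points of each $X\al$-orbit, then $|X|\leq|\C_X(\alpha)|^2$.
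\end{lemmma}

\begin{proof}
For uniformly random $x\in X$, the element $g=[\alpha,x]$ has Shannon entropy $\log_2[X:\C_X(\alpha)]$. It always moves at most $\frac1{16}$ of each orbit. Choose a base $o_1,\ldots,o_l$ for $X$ with basic orbit lengths $n_i\geq2$, so that $\prod n_i=|X|$. Let $\gamma\in X\al$ be uniformly random and independent of $x$. Then the points $o_i\gamma$ form a base with the same orbit lengths, and $g$ moves each of them with probability at most $\frac1{16}$.

Given $\gamma$ and the images under $g$ of the earlier base points, the image of $o_i\gamma$ has at most $n_i$ possible values. Revealing first whether the point is moved, we see that its conditional entropy is at most $H_2(\frac1{16})+\frac1{16}\log_2n_i\leq\frac12\log_2n_i$, where $H_2$ is the binary entropy function. By the chain rule, $[X:\C_X(\alpha)]\leq|X|^{1/2}$.
\end{proof}

\subsection{Binomial modules}

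For $\zeta\in\K^*$, let $B(d,\zeta)=\K[x]/(x^d-\zeta)$. An invertible operator on a $\K$-space is \textbf{$d$-full} if it has an invariant subspace isomorphic to some $B(d,\zeta)$. Equivalently, its minimal polynomial is divisible by some $x^d-\zeta$.

\begin{lemmma}\label{fullLem}
(1) Nonzero scalar multiples of a $d$-full operator are $d$-full, and a $d$-full operator is $d'$-full for every $d'\mid d$.

\noindent(2) If $b$ cyclically permutes $e$ independent subspaces and $b^e$ is $d$-full on one of them, then $b$ is $ed$-full.

\noindent(3) If $b_i$ is $d_i$-full for $i=1,2$ and $\gcd(d_1,d_2)=1$, then $b_1\otimes b_2$ is $d_1d_2$-full.

\noindent(4) If $\K$ has characteristic $p$ and $\zeta$ has order $r$, then $x^d-\zeta$ has a root of order $rd/d_p$ and multiplicity $d_p$.

\noindent(5) If $d\mid e$, $\eta\in\K^*$, and $F$ is a divisor of $x^e-\eta$ of degree greater than $e-e/d$, then $F$ is divisible by some $x^d-\zeta$.
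\end{lemmma}

\begin{proof}
Points (1) and (2) are immediate. For (3), use the subspace generated by $1\otimes1$. For (4), note that an epimorphism of finite cyclic groups maps the set of generators onto the set of generators.

For (5), write $x^e-\eta$ as a product of $e/d$ binomials $x^d-\zeta$. Distinct binomials are coprime. Suppose that one of them occurs $l$ times and does not divide $F$. Then one of its roots, of multiplicity $\kappa$ in the binomial, has multiplicity at least $l\kappa-(\kappa-1)\geq l$ in $(x^e-\eta)/F$. If this happened for every binomial, $(x^e-\eta)/F$ would have degree at least $e/d$.
\end{proof}

\begin{deffinition}
For a $\K\al$-module $M$, let $w_j(M)$ be the largest $s$ such that $M$ contains a direct sum of $s$ modules $B(d_i,\zeta_i)$ with $\Omega(d_i)=j$. Define $w_j^*(M)$ in the same way, requiring all $\zeta_i\neq1$.
\end{deffinition}

Both functions are superadditive on direct sums. Since $B(d,1)$ has a nonzero fixed vector,
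\begin{equation}\label{starEq}
w_j(M)\leq w_j^*(M)+\dim\C_M(\alpha).
\end{equation}

Let $X$ have order prime to the characteristic of $\K$, and let $\theta$ be an irreducible $\K X$-module whose $\alpha$-orbit has length $t$. The irreducible $\K[X\al]$-modules over $\theta$ are induced from extensions of $\theta$ to $X\langle\alpha^t\rangle$. They therefore differ only by multiplying $\alpha$ by a scalar, and have a common value of $w_j$, which we call $w_j(\theta)$. It is constant on $\alpha$-orbits and on Galois classes. Every $\K[X\al]$-module in which $\theta$ occurs has an irreducible submodule over $\theta$.

\subsection{The mass of a module}

Let $X$ be nilpotent. We call $V=\bigoplus_qV_q$ \textbf{admissible} for $X$ if each $V_q$ is an $\F_q[X\al]$-module centralized by $X_q$, almost all $V_q$ are zero, and $X$ is faithful on $V$. Let $\Theta_q$ be the set of isomorphism types of nontrivial irreducible $X$-constituents of $\overline{V_q}$. The \textbf{$j$-mass} of $V$ is
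\[
\mu_j(X,V)=\sum_q\log q\sum_{\theta\in\Theta_q}w_j(\theta).
\]
If the Galois class of $\theta\in\Theta_q$ has size $f$, then the central character of $\theta$ takes values in $\F_{q^f}$. Hence
\begin{equation}\label{galoisEq}
|\Z(X/\ker\theta)|<q^f.
\end{equation}

Let $E_j\in\mathbb{Z}[x]$ be the product of the cyclotomic polynomials $\Phi_t$ with $t\mid n$ and $\Omega(t)\leq j$. If $\alpha$ acts on an abelian group $A$, let $A^{E_j}$ be the image of $E_j(\alpha)$.

\begin{lemmma}\label{abLem}
Let $\alpha$ act on an abelian group $A$.

\noindent(1) If $A$ is an elementary abelian $p$-group, then $\dim A^{E_j}\geq w_j^*(\overline A)$.

\noindent(2) If $V$ is admissible for $A$, then $\mu_{j+1}(A,V)\geq\log|A^{E_j}|$.

\noindent(3) Let $A$ be a $p$-group with an elementary abelian $\alpha$-invariant quotient $M$. If $S$ is a $\K[A\al]$-module of characteristic other than $p$ on which $A$ is faithful, then $n\,w_{j+1}(S)\geq w_j^*(\overline M)$.
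\end{lemmma}

\begin{proof}
For (1): It suffices to show that $x^d-\zeta$ does not divide $E_j$ modulo $p$ if $\Omega(d)=j$ and $\zeta$ has order $r>1$. Take a root of order $v=rd/d_p$ and multiplicity $d_p$. Modulo $p$, it is a root of $\Phi_t$ only for $t=vp^i$, and then has multiplicity $\varphi(p^i)$. The condition $\Omega(t)\leq j$ forces $p^i<d_p$. Its multiplicity in $E_j$ is thus at most $\sum_{p^i<d_p}\varphi(p^i)<d_p$.

If a linear character $\theta$ of $A$ has orbit length $t$ with $\Omega(t)\leq j$, then $x^t-1$ divides $E_j$, so $\theta$ is trivial on $A^{E_j}$. Hence each $\theta$ that is nontrivial on $A^{E_j}$ has $w_{j+1}(\theta)\geq1$.

For (2): The group $A^{E_j}$ embeds in the product of the groups $A/\ker\theta$, with one such $\theta$ taken from each Galois class occurring in $V$. Apply (\ref{galoisEq}).

For (3): By (1), $A^{E_j}$ has rank at least $w_j^*(\overline M)$. So at least that many characters occurring in $S$ are nontrivial on $A^{E_j}$. Each $\alpha$-orbit of these has at most $n$ members and contributes to $w_{j+1}(S)$.
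\end{proof}

\subsection{Results from the literature}\label{litSec}

\begin{enumerate}
\item[(a)] (Thompson; see \cite[Theorem 5.3.11]{Gor}.) A $p$-group $N$ has a characteristic subgroup $P$, called \emph{critical}, such that $P/\Z(P)$ is elementary abelian, $[N,P]\leq\Z(P)$, and every nontrivial $p'$-automorphism of $N$ is nontrivial on $P$.
\item[(b)] (P\'alfy \cite{Pal}, Wolf \cite{Wol}.) A solvable group with a finite, faithful, completely reducible module $V$ has order at most $|V|^{9/4}$. Taking products, this also holds in mixed characteristic.
\item[(c)] Solvable subgroups of the symmetric group of degree $t$ have order at most $24^{t/3}$ \cite{Dix}, and chains of subgroups in that symmetric group have length at most $2t$ \cite{Bab}.
\item[(d)] (Using the CFSG.) A group with a fixed-point-free automorphism is solvable \cite{Row}. Simple groups are $2$-generated \cite{AG}. There is $\epsilon=\epsilon(n)>0$ such that in every sufficiently large almost simple group $H$, the equation $x^n=1$ has at most $|H|^{1-\epsilon}$ solutions \cite{LS}.
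\end{enumerate}

\section{Reduction to the main lemma}\label{sec3}

The main lemma reads as follows.

\begin{lemma}\label{mainLem}
Let $\alpha$ act on a $p$-group $P$, and let $Z$ be an $\alpha$-invariant central subgroup with $T=P/Z$ elementary abelian. Let $Q$ be a $p'$-group of automorphisms of $P$ that is normalized by $\alpha$ and centralizes $Z$, and suppose that $T$ is irreducible under $Q\al$. Let $S$ be a $\K[P\al]$-module of characteristic other than $p$. Assume:

(i) $\C_P(S)\leq Z$, the characters of $Z$ occurring in $S$ form one $\alpha$-orbit, and the product of the members of this orbit is trivial on $P'$;

(ii) some irreducible $Q\al$-constituent $T_0$ of $\overline T$ contains $B(d,\zeta)$ with $\zeta\neq1$;

(iii) $d=1$ or $[T,Q]=T$.

\noindent Then $w_{\Omega(d)+1}(S)\geq1$.
\end{lemma}

We assume it for the rest of this section. The first step is a quantitative version.

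Let $\alpha$ act on a nilpotent group $P$ such that each $W_p=P_p/\Z(P_p)$ is elementary abelian. For each $p$, let $Q_p$ be a $p'$-group of automorphisms of $W_p$ that is normalized by $\alpha$ and leaves the commutator map $W_p\times W_p\to\Z(P_p)$ invariant. Fix $j\geq0$. For a $Q_p\al$-section $U$ of $W_p$, let $\omega(U)$ be the sum of the values of $w_j^*$ on the $Q_p\al$-composition factors of $\overline U$. This is additive on exact sequences.

For a submodule $T\leq W_p$, let $P_T$ be its preimage in $P_p$. Call $T$ \textbf{liftable} if the group induced by $Q_p$ on $T$ is also induced by a $p'$-group of automorphisms of $P_T$ that is normalized by $\alpha$ and centralizes $\Z(P_p)$.

\begin{lemma}\label{classTwoLem}
For each $p$, let $U_p$ be a semisimple $Q_p\al$-submodule of $W_p$. Suppose that for every irreducible submodule $T\leq U_p$, we have $\omega(T)>0$, we have $[T,Q_p]=T$ if $j>0$, and $T$ is liftable if $\omega(T)\leq4n^5$. Then for every admissible $V$,
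\[
\sum_p\omega(U_p)\log p\lesssim\mu_{j+1}(P,V)+\log|\C_P(\alpha)|.
\]
\end{lemma}

\begin{proof}
Fix $p$, and write $U=U_p$, $Z=\Z(P_p)$ and $m_p=|\C_{P_p}(\alpha)|$. Let $Y$ range over the irreducible $P_p$-constituents of the $\overline{V_q}$ with $q\neq p$. Let $S_Y$ be an irreducible $P_p\al$-module over $Y$, and $\lambda_Y$ the character of $Z$ on $Y$. Put
\[
R_Y=\{w\in W_p\mid \lambda_Y^{\alpha^i}([w,W_p])=1\text{ for all }i\},\qquad s(Y)=\omega(U/(U\cap R_Y)).
\]
Each $R_Y$ is a $Q_p\al$-submodule containing the image of $\C_{P_p}(S_Y)$. By faithfulness, $\bigcap_YR_Y=0$. Call $Y$ \emph{small} if $s(Y)\leq4n^5$.

\medskip\noindent\emph{Step 1: If $Y$ is not small, then $w_{j+1}(Y)\geq s(Y)/(6n^6)$.}

Let $U^Y$ be a complement to $U\cap R_Y$ in $U$. Then $\overline{U^Y}$ contains a direct sum of $s(Y)$ modules $B(d,\zeta)$ with $\Omega(d)=j$ and $\zeta\neq1$. As $d\leq n$ and $\zeta^n=1$, one pair $(d,\zeta)$ occurs $s\geq s(Y)/n^2>4n^3$ times. Let $g$ be the minimal polynomial of $\zeta$ over $\F_p$, and put $M=\F_p[x]/(g(x^d))$. Then $\dim M\leq n$. Comparing elementary divisors, $U^Y$ contains the $\al$-module $M\otimes\F_p^s$.

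In a basis of $M$, the forms $\lambda_Y^{\alpha^i}([\cdot,\cdot])$ give at most $n^3$ bilinear forms on $\F_p^s$. Let $\Xi$ be a maximal subspace on which they all vanish. Its two-sided orthogonal space has codimension at most $2n^3\dim\Xi$. A complement to $\Xi$ in that space contains no nonzero common isotropic vector, so it has dimension at most $2n^3$ by Chevalley's theorem. Thus $s\leq(2n^3+1)\dim\Xi+2n^3$, and $\dim\Xi\geq s(Y)/(6n^5)$.

The preimage of $M\otimes\Xi$ in $P_p$ induces an abelian group on $S_Y$. The kernel of this action lies in $Z$, because $U^Y\cap R_Y=0$. Now apply Lemma \ref{abLem}(3).

\medskip\noindent\emph{Step 2: There are $Y_1,\ldots,Y_t$, nontrivial and with distinct $R_{Y_i}$, such that}
\begin{equation}\label{primeEq}
\omega(U)\leq4n^5\log_pm_p+6n^6\sum_iw_{j+1}(Y_i).
\end{equation}

Let $\nu_Y$ be the restriction to $P_p'$ of the product of the members of the $\alpha$-orbit of $\lambda_Y$. The group $P_p'$ is elementary abelian. Identifying the $p$-th roots of unity in each field with $\F_p$, we may view the $\nu_Y$ as $\alpha$-fixed linear forms on it. They span a space of dimension at most $\log_pm_p$. Choose small modules $Y$ whose $\nu_Y$ form a basis for the span of the $\nu_Y$ with $Y$ small. Let $U^{(0)}$ be the intersection of $U$ with the corresponding $R_Y$. Then $\omega(U/U^{(0)})\leq4n^5\log_pm_p$, and $\nu_Y([U^{(0)},W_p])=1$ for every small $Y$.

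As long as $U^{(i-1)}\neq0$, choose $Y_i$ with $U^{(i-1)}\not\leq R_{Y_i}$, and put $U^{(i)}=U^{(i-1)}\cap R_{Y_i}$. Then $\omega(U^{(i-1)}/U^{(i)})\leq s(Y_i)$. It remains to show that $s(Y_i)\leq6n^6w_{j+1}(Y_i)$.

If $Y_i$ is not small, this is Step 1. If it is small, choose an irreducible $T\leq U^{(i-1)}$ with $T\cap R_{Y_i}=0$. Then $0<\omega(T)\leq4n^5$, so $T$ is liftable. Lemma \ref{mainLem} applies to $P_T$ and $S_{Y_i}$, with $\Omega(d)=j$. It gives $w_{j+1}(Y_i)\geq1$, which suffices.

\medskip\noindent\emph{Step 3: Summation over $p$.}

Each $Y_i$ lies under some $\theta\in\Theta_q$ for the whole group $P$, and $w_{j+1}(\theta)\geq w_{j+1}(Y_i)$. For fixed $p$, different $Y_i$ give different Galois classes, since Galois conjugates have the same $R_Y$. By (\ref{galoisEq}), the primes $p$ for which a given class of size $f$ is used satisfy $\sum\log p\leq f\log q$. Multiply (\ref{primeEq}) by $\log p$ and sum over $p$, using $\prod m_p=|\C_P(\alpha)|$.
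\end{proof}

The next lemma is the base of our induction.

\begin{lemma}\label{baseLem}
Let $X$ be nilpotent, $m=|\C_X(\alpha)|$, and $V$ admissible for $X$. Then some $\alpha$-invariant subgroup $X_1\leq X$ satisfies $\log|X|\lesssim\mu_1(X_1,V)+\log m$.
\end{lemma}

\begin{proof}
Let $X_0$ be the intersection of the kernels of those $\theta\in\bigcup_q\Theta_q$ for which $w_1(\theta)\geq\dim\theta/(32n^2)$. By \ref{litSec}(b), $\log[X:X_0]\lesssim\mu_1(X,V)$.

Write each $X\al$-composition factor $S$ of each $\overline{V_q}$ as $\bigoplus_{o\in O_S}S_o$, where $X\al$ permutes the summands transitively and the stabilizer of $S_o$ is primitive on $S_o$. Suppose that $\alpha$ moves at least $\frac1{32}$ of $O_S$. Then it has at least $|O_S|/(32n)$ cycles of length $t>1$ there. On a summand in such a cycle, $\alpha^t$ has at least $\dim S_o/n$ independent eigenvectors. Hence $w_1(S)\geq\dim S/(32n^2)$, and $X_0$ centralizes $S$.

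Let $O$ be the disjoint union of the remaining sets $O_S$, and let $P$ be the kernel of $X_0$ on $O$. Lemma \ref{entropyLem}, applied to the group induced by $X$ on $O$, gives $[X_0:P]\leq m^2$. The group $P$ is faithful on the sum of the $S_o$ with $o\in O$.

On each such $S_o$, it acts as a subgroup of a nilpotent normal subgroup $H$ of a primitive linear group. Characteristic abelian subgroups of $H$ are scalar. If $H$ had class $l\geq3$, then $\gamma_{l-1}(H)$ would be abelian and noncentral. So $H$ has class at most $2$, and $H'$ is cyclic. If $|H_p'|=p^a$ with $a\geq2$, the $p^{a-1}$-th powers in $H_p$ would generate a noncentral abelian subgroup. So $|H'|$ is squarefree. It follows that each $W_p=P_p/\Z(P_p)$ is elementary abelian.

Since $E_0=x-1$, Lemma \ref{abLem}(2) gives $\log|\Z(P)|\leq\mu_1(\Z(P),V)+\log m$. Now apply Lemma \ref{classTwoLem} with $j=0$ and $Q_p=1$, taking for $U_p$ the sum of the nontrivial irreducible $\al$-submodules of $W_p$. Here $\omega(U_p)=\dim U_p$. Counting Jordan blocks gives $\dim W_p\leq n(\dim U_p+\dim\C_{W_p}(\alpha))$. Hence $\log[P:\Z(P)]\lesssim\mu_1(P,V)+\log m$. One of $X$, $P$ and $\Z(P)$ therefore serves as $X_1$.
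\end{proof}

\begin{theorem}\label{indTheo}
Let $1\leq h\leq\Omega(n)+1$. Let $G$ be solvable of Fitting height at most $h$, with $|\C_G(\alpha)|\leq m$. Let $V=\bigoplus V_q$ be a finite $G\al$-module that is faithful and completely reducible for $G$. Then some $\alpha$-invariant subgroup $X\leq L_{h-1}(G)$ satisfies
\[
\log[G:F_{h-1}(G)]\lesssim\mu_h(X,V)+\log m.
\]
\end{theorem}

\begin{proof}
The subgroup $N=L_{h-1}(G)$ is nilpotent and normal, so $V$ is admissible for its $\alpha$-invariant subgroups. The case $h=1$ is Lemma \ref{baseLem}. Let $h\geq2$, and put $m_p=|\C_{N_p}(\alpha)|$, so that $\prod m_p\leq m$.

Let $P$ be the product of critical subgroups $P_p$ of the $N_p$. Put $W=P/\Z(P)$, and let $A$ be generated by the elements of prime order in $\Z(P)$. Let $V^1$ and $V^2$ be the direct sums of the $G\al$-composition factors of $A$ and $W$, respectively. Both are completely reducible for $G$ and centralized by $N$. Let $G_i$ be the preimage of $F_{h-2}(G/\C_G(V^i))$.

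The group $J=L_{h-2}(G_1\cap G_2)$ centralizes $V^1$ and $V^2$. By coprime action, its $p'$-elements centralize $A_p$, $\Z(P_p)$ and $W_p$, hence $P_p$, hence $N_p$. Thus $J\cap N$ is hypercentral in $J$. Also $J/(J\cap N)$ is nilpotent, as $J\leq L_{h-2}(G)$. So $J$ is nilpotent, and $G_1\cap G_2\leq F_{h-1}(G)$. It is therefore enough to prove
\begin{align}
\log[G:G_1]&\lesssim\mu_h(A,V)+\log m,\label{firstEq}\\
\log[G_1:G_1\cap G_2]&\lesssim\mu_h(P,V)+\log m.\label{secondEq}
\end{align}
Put $j=h-1$.

\medskip\noindent\emph{Proof of (\ref{firstEq}).} Induction, applied to $G/\C_G(V^1)$ and $V^1$, gives a subgroup $X^1$ with $\log[G:G_1]\lesssim\mu_j(X^1,V^1)+\log m$. For each $\alpha$-orbit in $\Theta_p$, choose an irreducible $X^1\al$-submodule of $\overline{V^1_p}$ over it. The sum of these is direct. By (\ref{starEq}) and Lemma \ref{abLem}(1),
\[
\sum_{\theta\in\Theta_p}w_j(\theta)\leq n\,w_j(\overline{V^1_p})\leq n\dim(V^1_p)^{E_j}+n^2\log_pm_p.
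\]
The rank of an operator is at least the sum of its ranks on the factors of an invariant series. So $|(V^1)^{E_j}|\leq|A^{E_j}|$, and Lemma \ref{abLem}(2) gives (\ref{firstEq}).

\medskip\noindent\emph{Proof of (\ref{secondEq}).} Put $K=L_{h-2}(G_1)$. Induction, applied to $G_1/\C_{G_1}(V^2)$ and $V^2$, gives an $\alpha$-invariant subgroup $X^2$ of the image of $K$ with
\[
\log[G_1:G_1\cap G_2]\lesssim\mu_j(X^2,V^2)+\log m.
\]
Fix $p$, and let $H$ be generated by the $p'$-elements of the preimage of $X^2$ in $K$. As $K$ centralizes $V^1$, the group $H$ centralizes $Z=\Z(P_p)$. As $K/(K\cap N)$ is nilpotent, $H/(H\cap N)$ is a $p'$-group. Since $N$ centralizes $W_p$, it follows that $H$ induces a $p'$-group $Q_p$ on $W_p$, which leaves the commutator map invariant. The nontrivial irreducible $Q_p$-constituents of $\overline{W_p}$ are the members of the set $\Theta_p$ belonging to $(X^2,V^2)$.

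Partition $\Theta_p$ into classes $\sigma$ under $\alpha$ and the Galois group together. For each $\sigma$, choose an irreducible $Q_p\al$-submodule $T_\sigma\leq W_p$ whose $Q_p$-constituents form $\sigma$. The $T_\sigma$ are pairwise nonisomorphic, and $[T_\sigma,Q_p]=T_\sigma$. By (\ref{starEq}),
\begin{equation}\label{classEq}
\sum_{\theta\in\Theta_p}w_j(\theta)\leq n\sum_\sigma\omega(T_\sigma)+n\log_pm_p.
\end{equation}

We claim that at most $n\log_pm_p$ of the $T_\sigma$ are not liftable. Let $D$ be the group induced by $H\cap N_p$ on $P_p$. It is an $\alpha$-invariant section of $N_p$, and a $Q_p\al$-submodule of $\Hom(W_p,Z)$. At most $n\log_pm_p$ of its composition factors have a nonzero $\alpha$-fixed vector. Each of these is of type dual to at most one class $\sigma$.

Let $\sigma$ be any other class, and $T=T_\sigma$. The group $D_T$ induced by $D$ on $P_T$ embeds in $\Hom(T,Z)$. All its composition factors are therefore of type dual to $\sigma$, and $\alpha$ is fixed-point-free on $D_T$. In the group induced by $H$ on $P_T$, the subgroup $D_T$ is a normal Sylow $p$-subgroup. Let $Q_0$ be a complement. By the Schur--Zassenhaus theorem, $Q_0^\alpha=Q_0^y$ for some $y\in D_T$. We can write $y=z^{-1}z^\alpha$ with $z\in D_T$, and then $Q_0^{z^{-1}}$ is $\alpha$-invariant. This proves the claim.

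Discard the $T_\sigma$ with $\omega(T_\sigma)=0$, and the nonliftable ones with $\omega(T_\sigma)\leq4n^5$. Let $U_p$ be the sum of the others. By (\ref{classEq}), $\sum_{\theta\in\Theta_p}w_j(\theta)\lesssim\omega(U_p)+\log_pm_p$. The irreducible submodules of $U_p$ are the remaining $T_\sigma$, so Lemma \ref{classTwoLem} applies and gives (\ref{secondEq}).
\end{proof}

It remains to deal with the nonsolvable part. We multiply probabilities along a chief series, a device familiar from the study of word maps (compare \cite{LS}).

\begin{lemma}\label{radLem}
If $m=|\C_G(\alpha)|$, then $\log[G:\Rad(G)]\lesssim\log m$.
\end{lemma}

\begin{proof}
We may assume $\Rad(G)=1$. Let $\Soc(G)$ have $t$ simple factors. By \ref{litSec}(d), the product of each $\alpha$-orbit of factors contains a nontrivial fixed point. So $t\leq n\log_2m$.

Again by \ref{litSec}(d), there are $n_0$ and $\delta>0$, depending only on $n$, with the following property. If $S$ is nonabelian simple, $|S|>n_0$, and $\beta\in\Aut(S)$ satisfies $\beta^n=1$, then $x^n=1$ has at most $|S|^{1-\delta}$ solutions in $\Inn(S)\beta$. Let $\Pi$ be the product of the orders of the nonabelian composition factors of $G$ of order greater than $n_0$.

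Choose $g\in G\alpha$ uniformly at random. Counting conjugates of $\alpha$ shows that $g^n=1$ with probability at least $1/m$. Now reveal $g$ modulo the successive terms of a $G\al$-chief series of $G$. Consider a factor $N=S^l$ with $S$ nonabelian and $|S|>n_0$. Work modulo the term below $N$, and suppose that the coset $Ng$ is given and contains a solution $\gamma$ of $x^n=1$.

The element $\gamma$ has at least $l/n$ cycles on the simple factors. For a cycle of length $e$, the element $g^e$ induces on one of its factors a uniformly random member of $\Inn(S)\beta$, where $\beta$ is induced by $\gamma^e$. These members are independent for different cycles. So $g^n=1$ holds at this stage with conditional probability at most $|N|^{-\delta/n}$. It follows that $\Pi\leq m^{n/\delta}$.

We have $|\Soc(G)|\leq n_0^t\Pi$. The kernel $K$ of the action of $G$ on the $t$ factors has order at most $|\Soc(G)|^2$, because $|\Aut(S)|\leq|S|^2$ for a $2$-generated group $S$.

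Every group has a solvable subgroup whose order is at least the product of the orders of its abelian composition factors. This follows by induction: factor out a minimal normal subgroup if it is abelian, and otherwise pass to the normalizer of a nontrivial Sylow subgroup of it. Hence \ref{litSec}(c) gives $|G/K|\leq24^{t/3}n_0^{2t}\Pi$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainTheo}]
By Lemma \ref{radLem}, we may assume that $G$ is solvable. Put $H=F_{k+1}(G)$, and choose a prime $q\nmid n|G|$. Let $V=\F_q[H]$, where $H$ acts by right multiplication and $\alpha$ permutes the basis $H$.

Every eigenvalue of $\alpha$ on $\overline V$ has order dividing a cycle length of $\alpha$. If $\overline V$ contains $B(d,\zeta)$, then $q\nmid d$, as $\alpha$ is semisimple. By Lemma \ref{fullLem}(4), $d$ then divides a cycle length, so $\Omega(d)\leq k$. Thus $\mu_{k+1}(X,V)=0$ for all $\alpha$-invariant $X\leq L_k(H)$. Theorem \ref{indTheo} with $h=k+1$ gives $\log[H:F_k(G)]\lesssim\log|\C_G(\alpha)|$.

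By Gasch\"utz's theorem, $G/H$ acts faithfully and completely reducibly on a quotient of $H/F_k(G)$. So $[G:H]\leq[H:F_k(G)]^{9/4}$ by \ref{litSec}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{mainCor}]
Points (1) and (2) are immediate. For (3), consider the finite subgroups $H$ containing the given element. Each has a series $1=H_0\leq\cdots\leq H_{\Omega(n)}$ of normal subgroups with nilpotent factors and $[H:H_{\Omega(n)}]\leq m^{c(n)}$. Under intersection, the nonempty finite sets of such series form an inverse system. A member of its limit gives the required series.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharpProp}]
We use the standard construction by induced modules. Write $n=p_1\cdots p_l$ with the $p_i$ prime, and put $n_i=p_1\cdots p_i$ and $G_0=1$. Suppose that $G_i$ has Fitting height $i<l$, that $\alpha$ is fixed-point-free on it, and that $\alpha^{n_i}$ centralizes it.

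Choose a prime $q\equiv1\pmod n$ not dividing $|G_i|$. Induce an $\F_q$-valued character of order $p_{i+1}$ from $\langle\alpha^{n_i}\rangle$ to $G_i\al$, obtaining a module $V$. Then $G_i$ is faithful on $V$, and $\alpha^{n_i}$ acts as a scalar of order $p_{i+1}$. So $G_{i+1}=V\rtimes G_i$ has the same properties with $i+1$ in place of $i$.

The direct powers of $G_l$ prove the first assertion. For the second, take the direct powers of $G_l\times C$, where $C$ is solvable of Fitting height $l+1$ and centralized by $\alpha$.
\end{proof}

\section{Proof of the main lemma}\label{sec4}

We first collect criteria for an operator normalizing a group of symplectic type to be full. The proof then splits into cases according to the length of an orbit of irreducible modules.

\subsection{Three criteria}\label{weilSec}

Let $W$ be an $\F_p$-space with a nondegenerate alternating form $(\cdot,\cdot)$ and an isometry $\beta$. Let $Y$ be a $\K$-space of characteristic other than $p$, and let $\varepsilon\in\K$ have order $p$. Suppose that $\End(Y)$ has a basis of invertible operators $u_w$ ($w\in W$), and that $b$ is an invertible operator on $Y$, such that
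\[
u_vu_w\in\K^*u_{v+w},\qquad[u_v,u_w]=\varepsilon^{(v,w)},\qquad b^{-1}u_wb\in\K^*u_{w\beta}.
\]
For a subspace $M\leq W$, the span $\mathcal A_M$ of the $u_w$ with $w\in M$ is a twisted group algebra of dimension $|M|$, hence semisimple.

If $M$ is $\beta$-invariant and $\beta^l=1$ on $M$, then $b^{-l}u_wb^l=\psi(w)u_w$ for a $\beta$-invariant homomorphism $\psi:M\to\K^*$. In particular, $b^l$ centralizes $\mathcal A_M$ if $\C_M(\beta)=0$.

An orthogonal decomposition of $W$ into $\beta$-invariant subspaces gives tensor decompositions of $Y$ and $b$, by the Skolem--Noether theorem. Each factor is again of the above kind. We say that a summand is $a$-full if the corresponding factor of $b$ is. By Lemma \ref{fullLem}(3), if two different summands are $a_1$-full and $a_2$-full with $\gcd(a_1,a_2)=1$, then $b$ is $a_1a_2$-full.

\begin{lemmma}\label{isoLem}
If $\beta$ has order $a$ on a totally isotropic invariant subspace $M$, then $b$ is $a$-full.
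\end{lemmma}

\begin{proof}
We have $\mathcal A_M\cong\K^{|M|}$. The character group of $M$ permutes the primitive idempotents regularly. So $b$ acts on them as an affine map whose linear part has order $a$.

By the primary decomposition, an invertible affine map over $\F_p$ is the direct product of one with a fixed point, which is conjugate to a linear map, and one of $p$-power order. Each of these has a cycle whose length is its order, and so does the product. Thus $b$ has a cycle on the idempotents of length divisible by $a$. Apply Lemma \ref{fullLem}(1,2) to their images.
\end{proof}

\begin{lemmma}\label{countLem}
Let $M$ be $\beta$-invariant with $\C_M(\beta)=0$ and $\beta^l=1$ on $M$. Put $s=\sum_{i=1}^{l-1}[M:\C_M(\beta^i)]^{-1}$. If $a\mid l$ and $(a-1)s<1$, then $b$ is $a$-full.
\end{lemmma}

\begin{proof}
The centralizer of $b$ in $\mathcal A_M$ has dimension at most the number of $\beta$-orbits on $M$, which is $|M|(1+s)/l$. Consider a $b$-orbit of $t$ simple components of $\mathcal A_M$, one of which is $\End(Y_0)$. On this component, $b^t$ acts as conjugation by an operator $b_0$. Let $\delta$ be the degree of the minimal polynomial of $b_0$. The orbit contributes $t(\dim Y_0)^2$ to $\dim\mathcal A_M=|M|$. By the Jordan form and the Cauchy--Schwarz inequality, it contributes at least $(\dim Y_0)^2/\delta$ to the dimension of the centralizer. So some orbit has
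\[
t\delta\geq l/(1+s)>l-l/a.
\]
The $Y_0$-homogeneous component of $Y$ is nonzero, and $b^t$ acts on it as a tensor product $b_0\otimes b_1$. An eigenvector of $b_1$ gives a $b^t$-invariant copy of $Y_0$. On the direct sum of its $t$ translates under $b$, the minimal polynomial of $b$ has degree $t\delta$. Moreover, $b^l$ is scalar there, because it centralizes $\mathcal A_M$. Apply Lemma \ref{fullLem}(5).
\end{proof}

\begin{lemmma}\label{uniLem}
Let $\kappa>1$ be a power of $p$, and let $z\in W$ have annihilator $(y-1)^\kappa$ under $\beta$. If $p=2$, assume that $b^\kappa$ commutes with $u_z$. Then $b$ is $\kappa$-full.
\end{lemmma}

\begin{proof}
Let $M$ be the $\be$-module generated by $z$, and $M_i=M(\beta-1)^{\kappa-i}$ its unique submodule of dimension $i$. The radical of the form on $M$ is some $M_r$ with $\kappa-r$ even. Since $\beta$ is an isometry, $M_i\perp M_{i'}$ whenever $i+i'\leq\kappa+r$. So $M_{(\kappa+r)/2}$ is totally isotropic. If $r>0$, then $\beta$ has order $\kappa$ on it, and Lemma \ref{isoLem} applies.

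If $r=0$, then $p=2$. Put $\sigma=\beta^{\kappa/2}$ and $g=b^{\kappa/2}$. Nondegeneracy gives
\[
1=(z,z(\beta-1)^{\kappa-1})=\sum_{i=0}^{\kappa-1}(z,z\beta^i)=(z,z\sigma),
\]
since the terms for $i$ and $\kappa-i$ cancel. Thus $u_z$ and $u'=g^{-1}u_zg$ anticommute. As $g$ interchanges them, it negates $u_zu'$. This product lies in the commutative algebra $\mathcal A_{M_{\kappa/2}}$ and is invertible. So $g$ fixes no primitive idempotent of that algebra, whereas $g^2$ fixes all of them. Hence $b$ has a cycle of length $\kappa$ on the idempotents.
\end{proof}

\subsection{Two numerical estimates}

\begin{lemmma}\label{numLem}
Let $\F$ be a field of order $N\geq3$, let $\eta\in\F^*$ have order $r$, and let $\beta$ be multiplication by $y$ on $M=\F[y]/(y^a-\eta)$. Put $s_\nu=\sum_{i=1}^{ar-1}[M:\C_M(\beta^i)]^{-\nu}$. Then

(1) $(a-1)s_1<1$, \qquad (2) $(ar-1)s_2<1$.
\end{lemmma}

\begin{proof}
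The operator $\beta^i$ permutes the $a$ coordinate lines in $\gcd(i,a)$ cycles. It has a nonzero fixed vector only if $r$ divides $i/\gcd(i,a)$, and then the fixed space has dimension $\gcd(i,a)=\gcd(i/r,a)$. Hence
\[
s_\nu\leq a(r-1)N^{-\nu a}+\sum_{i=1}^{a-1}N^{-\nu(a-\gcd(i,a))}.
\]

For (1): The case $a=1$ is trivial. Note that $r-1\leq N-2$. For $a=2$, we get $s_1\leq\frac14+\frac13$. For $a\geq3$, we have $(N-2)N^{-a}\leq3^{-a}$. This gives $s_1\leq\frac13,\frac{19}{81},\frac{17}{243}$ for $a=3,4,5$ respectively. For $a\geq6$, it gives
\[
(a-1)s_1\leq a(a-1)3^{-a}+(a-1)^23^{-a/2}\leq\tfrac{30}{729}+\tfrac{25}{27}<1.
\]

For (2): By the binomial theorem, $N^a>a^2(N-1)\geq a^2r$. So $\xi=(ar-1)N^{-a}<1/a$, and $(ar-1)s_2\leq\xi^2+(a-1)\xi<1$.
\end{proof}

\subsection{The setting for the case distinction}

Assume the hypotheses of Lemma \ref{mainLem}, and let $\lambda$ be a character of $Z$ occurring in $S$. If $\lambda$ is trivial on $P'$, then so are its conjugates. In that case $P/\C_P(S)$ is abelian with quotient $T$, and Lemma \ref{abLem}(3) finishes the proof. So assume that $\lambda$ is nontrivial on $P'$.

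Let $Y$ be an irreducible $P$-constituent of $S$ over $\lambda$. Let $e$ be the length of its $\alpha$-orbit, and put $\beta=\alpha^e$. We may take $Y$ to be a $\beta$-invariant subspace of $S$. Let $b$ be the restriction of $\beta$ to $Y$. By Lemma \ref{fullLem}(1,2), it suffices to show that $b$ is $a$-full for some $a$ such that $ea$ is a proper multiple of $d$.

Define an alternating form on $T$ by $\varepsilon^{(v,w)}=\lambda([v,w])$. Its radical $R$ is a proper $Q\be$-submodule. As $T$ is irreducible under $Q\al$, we have $\bigcap_{i=0}^{e-1}R\alpha^i=0$. By Clifford's theorem, $T$ is a direct sum of $\alpha$-conjugate irreducible $Q\be$-modules. Thus $T=R\oplus W$ for a nonzero $Q\be$-submodule $W$, and $\beta$ has the same minimal polynomial on $W$ as on $T$.

For $w\in W$, let $u_w$ be the action on $Y$ of a preimage of $w$ in $P$. The preimage of $R$ acts on $Y$ by scalars, so these operators span $\End(Y)$. They are independent because the form is nondegenerate on $W$. We are thus in the situation of Subsection \ref{weilSec}.

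\subsection{Case: $e\mid d$}

Put $a=d/e$. Let $r>1$ be the order of $\zeta$, and $g$ its minimal polynomial over $\F_p$. By (ii), $T$ contains $\F_p[x]/(g(x^d))$. As a $\be$-module, this is the direct sum of $e$ copies of
\[
M=\F_p[y]/(g(y^a))\cong\F_p(\zeta)[y]/(y^a-\zeta).
\]

By (i), the product $\prod_{i=0}^{e-1}\lambda^{\alpha^i}$ is trivial on $P'$. So the $e$ conjugates of our form, whose radicals are the $R\alpha^i$, have sum zero. In particular $e\geq2$, and any vector in $\bigcap_{i=1}^{e-1}R\alpha^i$ also lies in $R$, hence is zero. Since $T/R\alpha^i\cong W$ as $\be$-modules, $T$ embeds in the direct sum of only $e-1$ copies of $W$.

Thus $e$ copies of $M$ embed in $e-1$ copies of $W$. For an irreducible polynomial $f$ and an integer $i\geq1$, the number of elementary divisors that are divisible by $f^i$ cannot increase on passing to a submodule. It follows that $W$ contains $M\oplus M$.

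Apply Lemma \ref{countLem} to $M\oplus M$, with $l=ar$. By Lemma \ref{numLem}(2), $b$ is $ar$-full. As $ear=dr$, this case is finished.

\subsection{Case: $e\nmid d$}

Put $a=d/\gcd(d,e)$. Then $ea$ is a proper multiple of $d$, and we show that $b$ is $a$-full. We may assume $a>1$, so that $[T,Q]=T$ by (iii).

In $B(d,\zeta)$, the elements $1,x^e,\ldots,x^{e(a-1)}$ are independent, and $x^{ea}=\eta$, where $\eta=\zeta^{e/\gcd(d,e)}$. So the minimal polynomial of $\beta$ on $T_0$, and hence on $W$, is divisible by $y^a-\eta$. If $\eta\neq1$, then $W$ contains $\F_p(\eta)[y]/(y^a-\eta)$, and Lemmata \ref{countLem} and \ref{numLem}(1) finish the proof.

Assume therefore that $\eta=1$. Write $a=\kappa a'$ with $\kappa=a_p$. For $v$ prime to $p$, let $W(v)$ be the sum of the primary components of $W$ on which the eigenvalues of $\beta$ have order $v$. Then $W$ is the orthogonal direct sum of the $W(v)$.

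\subsubsection{Subcase: $p$ is odd}

If $\kappa>1$, then $W(1)$ is $\kappa$-full by Lemma \ref{uniLem}. If $a'>1$, then $W(1)^\perp$ contains $M=\F_p[y]/((y^{a'}-1)/(y-1))$. Here $\C_M(\beta)=0$, and the indices $[M:\C_M(\beta^i)]$ are the same as for $\F_p[y]/(y^{a'}-1)$. By Lemma \ref{countLem} and Lemma \ref{numLem}(1) with $r=1$, the summand $W(1)^\perp$ is $a'$-full. So $b$ is $a$-full.

\subsubsection{Subcase: $p=2$ and $\overline W$ is reducible under $Q\be$}

The module $\overline T$ is a direct sum of Galois conjugates of $T_0$, and $T_0$ is a direct sum of $\alpha$-conjugate irreducible $Q\be$-modules. So $\overline W$ is semisimple, and on each of its irreducible summands, the minimal polynomial of $\beta$ is divisible by $y^a-1$. Therefore $W$ contains two independent copies of $\F_2[y]/(y^a-1)$.

If $a'>1$, let $f$ be an irreducible factor of $\Phi_{a'}$ over $\F_2$. Then $W(a')$ contains a sum $M$ of two copies of $\F_2[y]/(f)$, and $|M|>a'^2$. In Lemma \ref{countLem} with $l=a'$, we have $s=(a'-1)/|M|$. Hence $W(a')$ is $a'$-full.

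If $\kappa>1$, let $M=\ker(\beta-1)^\kappa\leq W(1)$, and let $\psi:M\to\{\pm1\}$ describe the action of $b^\kappa$. The subspace $\ker(\beta-1)^{\kappa-1}$ has codimension at least $2$ in $M$, so some $z\in\ker\psi$ lies outside it. By Lemma \ref{uniLem}, $W(1)$ is $\kappa$-full. So $b$ is $a$-full.

\subsubsection{Subcase: $p=2$ and $\overline W$ is irreducible under $Q\be$}

The operator $\beta$ permutes the $Q$-homogeneous components of $\overline W$ transitively. The module $\overline W$ is self-dual and has no trivial $Q$-constituent. Since $|Q|$ is odd, no nontrivial irreducible $Q$-module is self-dual. The number $t$ of components is therefore even. The minimal polynomial $F$ of $\beta$ on $W$ is a polynomial in $y^t$, and hence a square in $\F_2[y]$.

We use the following observation. If $f$ is irreducible and $M\cong\F_2[y]/(f^{2i})$ is a $\be$-submodule of $W$, then $Mf(\beta)^i$ is totally isotropic. Indeed, the adjoint of $f(\beta)$ is $f(\beta^{-1})$. If $f$ is self-reciprocal, then $f(\beta)^if(\beta^{-1})^i$ annihilates $M$. Otherwise $f(\beta^{-1})$ is invertible on $M$, and $M$ itself is totally isotropic.

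Let $f$ be an irreducible factor of $\Phi_{a'}$. Then $f^2\mid F$, so $W(a')$ is $a'$-full by the observation and Lemma \ref{isoLem}. We may thus assume $\kappa>1$.

Suppose that some irreducible $f$, with roots of order $v$, has multiplicity greater than $\kappa$ in $F$. This multiplicity is then at least $\kappa+2$. So $W(v)$ contains a totally isotropic copy of $\F_2[y]/(f^{\kappa/2+1})$, on which $\beta$ has order $v\kappa$. By Lemma \ref{isoLem}, $W(v)$ is $v\kappa$-full. If $v=a'$, we are done. If not, we combine $W(v)$ with $W(a')$.

Finally, suppose that all multiplicities in $F$ are at most $\kappa$. Then $\tau=\beta^{\kappa l}$ is trivial on $W$ for some odd $l$. For $x\in Q$, the element $[x,\tau]\in Q$ centralizes $W$ and $Z$. Having odd order, it centralizes the preimage $P_W$ of $W$ in $P$. So $\tau$ commutes with $Q$ on $P_W$. The character $w\mapsto\lambda([w,\tau])$ of $W$, which describes the action of $b^{\kappa l}$ on the $u_w$, is therefore $Q$-invariant. It is trivial because $[W,Q]=W$.

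Choose $z\in W(1)$ with annihilator $(y-1)^\kappa$. Conjugation by $b^\kappa$ multiplies $u_z$ by a sign, and conjugation by $b^{\kappa l}$ multiplies it by the same sign. So $b^\kappa$ commutes with $u_z$, and $W(1)$ is $\kappa$-full by Lemma \ref{uniLem}. Combining this with $W(a')$ if $a'>1$, we find that $b$ is $a$-full. This completes the proof of Lemma \ref{mainLem}.\qed

\end{document}
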